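\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\E}{\mathcal E}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Bernoulli convolutions and polynomials of bounded length]
{Bernoulli convolutions of dimension less than one and polynomials of bounded length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu_\be$ be the Bernoulli convolution with parameter $\be\in(1,2)$. We show that there is an absolute constant $L$ with the following property: if $\dim(\mu_\be)<1$ and $\be$ is not conjugate to $1/\be$, then the minimal polynomial of $\be$, multiplied by suitable cyclotomic polynomials, is a sum of at most $L$ monomials $\pm x^n$.

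The main step is to prove the same conclusion for every non-reciprocal algebraic number, with $L$ depending only on its Mahler measure. This also settles the non-reciprocal case of Boyd's conjecture that Mahler measures form a closed set, and of Varj\'u's question whether Garsia's entropy is lower semicontinuous.

For arbitrary $\be$, we show that $\dim(\mu_\be)\le1-\e$ forces an exact overlap between two words which differ in a number of places bounded in terms of $\e$ alone.
\end{abstract}

\maketitle

\section{Introduction and summary}
\label{sec:intro}

Let $\be\in(1,2)$, and let $a_j$, $j\in\BZ$, be independent random digits, each equal to $0$ or $1$ with probability $1/2$. The {\em Bernoulli convolution} $\mu_\be$ is the law of $\sum_{j\ge1}a_j\be^{-j}$. It is exact-dimensional \cite{FH}, and we write $\dim(\mu_\be)$ for its dimension. For a finite set $S\subset\BZ$ put
\[
X_S=\sum_{j\in S}a_j\be^{-j}.
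\]
Write $[n]=\{0,\dots,n-1\}$ and $H_n(\be)=H(X_{[n]})$, where $H$ is Shannon entropy. {\em Garsia's entropy} is
\[
H_\be=\lim_{n\to\infty}\frac{H_n(\be)}{n\log\be}.
\]
Hochman \cite{Hochman}, for algebraic $\be$, and Varj\'u \cite{V-tr}, for transcendental $\be$, proved that it determines the dimension.

\begin{thm}[Hochman, 2014; Varj\'u, 2019]\label{thm:HV}
For all $\be\in(1,2)$ we have $\dim(\mu_\be)=\min\{H_\be,1\}$.
\end{thm}

Hare and Sidorov \cite{HS} showed that the dimension is always at least $0.82$. This was raised to $0.96399$ in \cite{KPV} and to $0.98040856$ in \cite{FF}, which is within $10^{-6}$ of the value at the tribonacci number. The size of a possible dimension drop is therefore well understood. The present paper is about where a drop can occur, that is, about the {\em exceptional set}
\[
\E=\{\be\in(1,2):\dim(\mu_\be)<1\}.
\]

By work of Garsia \cite{Garsia63}, $\E$ contains the Pisot numbers in $(1,2)$, and for a long time no other elements were known. Recently OpenAI \cite{OAI-sing} found non-Pisot parameters for which $\mu_\be$ is singular, and Cheng, Fang, Ma and Zhang \cite{CFMZ} proved that the two quartic Salem numbers in $(1,2)$ belong to $\E$. So $\E$ is not the set of Pisot numbers in $(1,2)$, and one would like to know what structure it does have.

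We need some terminology. The {\em Mahler measure} of a non-zero Laurent polynomial $F$ in $r$ variables is
\[
M(F)=\exp\int_{[0,1]^r}\log\bigl|F(e^{2\pi it_1},\dots,e^{2\pi it_r})\bigr|\,dt,
\]
and its {\em length} is the sum of the absolute values of its coefficients. For an algebraic number $\be$ we let $M(\be)$ be the Mahler measure of its minimal polynomial over $\BZ$; for transcendental $\be$ we put $M(\be)=\infty$. A non-zero number is {\em reciprocal} if it is algebraic and conjugate to its inverse, and {\em non-reciprocal} otherwise. For instance, every $\be\in(1,2)$ of odd degree is non-reciprocal.

Every $\be\in\E$ is a root of a polynomial with coefficients in $\{-1,0,1\}$. Breuillard and Varj\'u \cite{BV} proved that
\begin{equation}\label{eq:BV}
0.44\log\min\{2,M(\be)\}\le H_\be\log\be\le\log\min\{2,M(\be)\},
\end{equation}
and Varj\'u \cite{V-tr} showed that $M$ is bounded on $\E\cap(1,2-\e)$ for each $\e>0$. However, very little is known about numbers of bounded Mahler measure and unbounded degree. As far as we are aware, even the non-reciprocal part of $\E$ was not known to be nowhere dense. Our main theorem shows that it is very rigid.

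\begin{thm}\label{thm:main}
There is an absolute constant $L$ such that the following holds for every $\be\in(1,2)$ with $H_\be\le1$, and in particular for every $\be\in\E$.
\begin{enumerate}
\item We have $M(\be)<10$.
\item If $\be$ is non-reciprocal and $f$ is its minimal polynomial, then $f\Phi$ has length at most $L$ for some product $\Phi$ of cyclotomic polynomials.
\end{enumerate}
\end{thm}

Thus the non-reciprocal exceptional parameters lie in finitely many families in which only the exponents vary. The model is the family $x^{n+1}-2x^n+1$ of multinacci numbers or, more generally, Amara's families of Pisot numbers \cite{Amara}.

Part (2) comes from a purely arithmetic statement. Call a non-zero polynomial $F\in\BZ[y_1^{\pm1},\dots,y_r^{\pm1}]$ {\em strongly non-reciprocal} if $F(y)$ and $F(y^{-1})$ are coprime in $\BQ[y_1^{\pm1},\dots,y_r^{\pm1}]$. The minimal polynomial of a non-reciprocal algebraic number has this property.

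\begin{thm}\label{thm:short}
For every $C\ge1$ there exists $L(C)$ with the following property. If $f\in\BZ[x]$ is strongly non-reciprocal and $M(f)\le C$, then $f\Phi$ has length at most $L(C)$ for some product $\Phi$ of cyclotomic polynomials.
\end{thm}

The bound does not depend on the degree of $f$. Since $M(f)=M(f\Phi)$ never exceeds the length of $f\Phi$, the theorem says that the obvious reason for such an $f$ to have bounded Mahler measure is the only one. It applies, for example, to all Garsia numbers, and to all Pisot numbers of degree at least three in a bounded interval.

We give two further consequences. Boyd \cite{Boyd} conjectured in 1981 that the Mahler measures of integer polynomials in any number of variables form a closed set, and he observed that this would imply Lehmer's conjecture. Dobrowolski and Smyth \cite{DS} proved closedness for polynomials with a bounded number of terms. For non-reciprocal numbers the classical result is that of Smyth \cite{Smyth}, who showed that their least Mahler measure is $1.3247\ldots$ and that this value is isolated.

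\begin{thm}\label{thm:boyd}
The Mahler measures of strongly non-reciprocal integer polynomials, in any number of variables, form a closed set. In particular, the set of Mahler measures of non-reciprocal algebraic numbers has countable closure.
\end{thm}

Varj\'u \cite[Section~3.2]{V-survey} asked whether Garsia's entropy is lower semicontinuous, and raised the same possibility for the Mahler measure. We show that both can fail only along reciprocal numbers.

\begin{thm}\label{thm:lsc}
Let $\be_n\in(1,2)$ be non-reciprocal and let $\be_n\to\be\in(1,2)$. Then
\[
\liminf_{n\to\infty}H_{\be_n}\ge H_\be\qquad\text{and}\qquad\liminf_{n\to\infty}M(\be_n)\ge M(\be).
\]
\end{thm}

Together with Theorem~\ref{thm:main}(1), this gives the following.

\begin{cor}
The non-reciprocal elements of $\E$ form a set with countable closure. Every transcendental $\be\in(1,2)$ has a neighbourhood which contains none of them.
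\end{cor}

Our last theorem covers all parameters, reciprocal or not, at the price of a bound which depends on the size of the drop. Put
\[
H_\be^{(K)}=\min_{1\le|S|\le K}\frac{H(X_S)}{|S|\log\be}.
\]
Only the cardinality of $S\subset\BZ$ is restricted here; its elements may be arbitrarily far apart.

\begin{thm}\label{thm:sparse}
For every $\e>0$ there exists $K$ such that for all $\be\in(1,2)$,
\[
\dim(\mu_\be)\le\min\{H_\be^{(K)},1\}\le\dim(\mu_\be)+\e.
\]
Consequently, if $\dim(\mu_\be)<1-\e$, then $\be$ is a root of a non-zero polynomial which has at most $K$ non-zero coefficients, all equal to $\pm1$.
\end{thm}

Theorems~\ref{thm:short} and~\ref{thm:boyd} are proved in Section~\ref{sec:short}, Theorems~\ref{thm:main} and~\ref{thm:lsc} in Section~\ref{sec:entropy}, and Theorem~\ref{thm:sparse} in Section~\ref{sec:sparse}. We do not compute the constants $L$ and $K$. We also leave the reciprocal case of Theorems~\ref{thm:main}(2) and \ref{thm:short}--\ref{thm:lsc} open; see Remark~\ref{rmk:reciprocal}.

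\section{Short multiples}
\label{sec:short}

For $f\in\BZ[x]$ put $f^*(x)=x^{\deg f}f(1/x)$. As in the work of Salem \cite{Salem} and Smyth \cite{Smyth}, we write $f^*/f$ as a quotient of two Blaschke products. The new step is a pigeonhole argument on a set of exponents of bounded cardinality, adapted to the largest Taylor coefficients of these products. The number of coefficients to be treated as large is chosen by the increment argument familiar from regularity lemmas.

We start with the standard construction of F{\o}lner sets from polynomial growth.

\begin{lemma}\label{lem:folner}
For all $n\ge0$ and $\eta>0$ there is an integer $\kappa(n,\eta)$ such that for each $J\subset\BZ$ with $|J|\le n$ one can find a non-empty $S\subset\BZ$ with
\[
|S|\le\kappa(n,\eta),\qquad|S+J|\le(1+\eta)|S|.
\]
\end{lemma}

\begin{proof}
Let $S_t$ be the set of sums of at most $t$ elements of $J$, with repetitions allowed and $S_0=\{0\}$. Then $|S_t|\le(t+1)^n$ and $S_t+J\subset S_{t+1}$. Choose $T$ with $(1+\eta)^T>(T+1)^n$. For some $t<T$ we must have $|S_{t+1}|\le(1+\eta)|S_t|$. Take $S=S_t$ and $\kappa=(T+1)^n$.
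\end{proof}

\begin{lemma}\label{lem:round}
Let $Y$ be a finite sum of independent symmetric random variables, the $i$th of which is bounded by $c_i$ in modulus, and suppose $\sum c_i^2\le t^2$. Then $Z=\lfloor Y+\frac12\rfloor$ satisfies
\[
H(Z)\le\min\{\log(1+2t)+2,\ 100t^3\}.
\]
\end{lemma}

\begin{proof}
The even moments of $Y$ do not exceed those of a centred normal variable of variance $t^2$, so $\BE Y^2\le t^2$ and $\BE Y^6\le15t^6$. Since $Z=0$ when $|Y|<\frac12$, we have both $|Z|\le2|Y|$ and $|Z|\le(2Y)^6$. Hence $u=\BE|Z|\le\min\{2t,960t^6\}$.

Among distributions on the non-negative integers with mean $u$, the geometric one has the largest entropy. Adding the entropy of the sign, we get
\[
H(Z)\le\log(1+u)+u\log(1+1/u)+\min\{u,1\}\log2.
\]
The last two terms are each at most $1$, which gives the first bound. As $\log(1+x)\le\sqrt x$, all three terms are at most $\sqrt u$, which gives the second.
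\end{proof}

\begin{prop}\label{prop:ratio}
For every $C\ge1$ there exists $L_0(C)$ such that the following holds. If $f\in\BZ[x]$ is strongly non-reciprocal, $f(0)\ne0$ and $M(f)\le C$, then
\[
Pf^*=Af
\]
for some non-zero $P,A\in\BZ[x^{\pm1}]$ of length at most $L_0(C)$.
\end{prop}

\begin{proof}
Write $f(z)=c\prod(z-\alpha)$. No root lies on the unit circle, since it would also be a root of $f^*$. The real polynomial
\[
G(z)=c\prod_{|\alpha|>1}(z-\alpha)\prod_{|\alpha|<1}(1-\overline\alpha z)
\]
has no zeros in the closed unit disc. Moreover, $|G(0)|=M(f)$, and $|G|=|f|=|f^*|$ on the circle. Put
\[
\varphi=f/G=\sum\varphi_jz^j,\qquad\psi=f^*/G=\sum\psi_jz^j,\qquad w_j=\tfrac12(\varphi_j^2+\psi_j^2),
\]
with $\varphi_j=\psi_j=0$ for $j<0$. By Parseval's identity, $\sum w_j=1$.

If $P,A\in\BZ[z^{\pm1}]$ and $Pf^*\ne Af$, then the lowest non-zero Laurent coefficient of $P\psi-A\varphi=(Pf^*-Af)/G$ is a non-zero integer divided by $G(0)$. Therefore,
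\begin{equation}\label{eq:gap}
\text{if all coefficients of $P\psi-A\varphi$ have modulus $<1/C$, then $Pf^*=Af$.}
\end{equation}

\smallskip\noindent{\em Choice of the exponents.}
Fix an integer $N=N(C)\ge1$ so large that
\begin{equation}\label{eq:N}
\tfrac32\bigl(\log(1+6CN)+2\bigr)+1<2\log(2N+1),
\end{equation}
and put $\de=(2700\,C^3N^3)^{-1}$. Define $n_0=1$ and $n_{i+1}=n_i+\kappa(n_i,\frac12)$. Let $W(n)$ be the sum of the $n$ largest of the numbers $w_j$. As $W$ is non-decreasing and at most $1$, there is $i\le\de^{-2}$ such that
\[
W(n_{i+1})-W(n_i)\le\de^2.
\]
Let $J$ be the set of indices of the $n_i$ largest $w_j$, and take $S$ from Lemma~\ref{lem:folner} with $\eta=\frac12$. Then $|S|\le n_{i+1}-n_i$, which is bounded in terms of $C$.

For $k\in\BZ$ put $\sigma_k=\bigl(\sum_{s\in S}w_{k-s}\bigr)^{1/2}$. If $k\notin S+J$, then $k-S$ is disjoint from $J$, and the union of these two sets has at most $n_{i+1}$ elements. Hence
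\begin{equation}\label{eq:sigma}
\sigma_k\le1\ \text{ for all }k,\qquad\sigma_k\le\de\ \text{ for }k\notin S+J,\qquad\sum_k\sigma_k^2=|S|.
\end{equation}

\smallskip\noindent{\em The pigeonhole argument.}
Let $P=\sum_{s\in S}p_sz^s$ and $A=\sum_{s\in S}q_sz^s$, where the $2|S|$ coefficients are independent and uniform on $\{-N,\dots,N\}$. Put
\[
Y_k=2C\sum_{s\in S}(p_s\psi_{k-s}-q_s\varphi_{k-s}),\qquad Z_k=\lfloor Y_k+\tfrac12\rfloor.
\]
Thus $Y_k/(2C)$ is the $k$th coefficient of $P\psi-A\varphi$. Lemma~\ref{lem:round} applies to $Y_k$ with $t=3CN\sigma_k$. We use its first bound for $k\in S+J$ and its second bound for the other $k$. By \eqref{eq:sigma} and \eqref{eq:N},
\begin{align*}
H\bigl((Z_k)_{k\in\BZ}\bigr)&\le|S+J|\bigl(\log(1+6CN)+2\bigr)+2700\,C^3N^3\de\sum_k\sigma_k^2\\
&<2|S|\log(2N+1).
\end{align*}
The right-hand side is the entropy of $(P,A)$. So two different pairs produce the same sequence $(Z_k)$.

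Now let $(P,A)\ne(0,0)$ denote the difference of these two pairs. All coefficients of $P\psi-A\varphi$ have modulus at most $1/(2C)$, so $Pf^*=Af$ by \eqref{eq:gap}. In particular, neither $P$ nor $A$ is zero. Both have length at most $2N|S|$.
\end{proof}

The polynomial $P$ is already a multiple of $f$ of bounded length. To control the cofactor we pass to several variables, as is customary in Schinzel's theory of lacunary polynomials \cite{Schinzel}. For $v\in\BZ^r$ write $F(x^v)=F(x^{v_1},\dots,x^{v_r})$. Call a sequence of vectors $v^{(n)}\in\BZ^r$ {\em generic} if each non-zero vector of $\BZ^r$ is orthogonal to only finitely many of its terms.

We use two known theorems. The first was conjectured by Schinzel; see Zannier's appendix to \cite{Schinzel}, or \cite[Theorem~1.6]{BMZ}. For the second see \cite{Lawton}.

\begin{thm}[Bombieri and Zannier]\label{thm:BZ}
Let $F,G\in\BQ[y_1^{\pm1},\dots,y_r^{\pm1}]$ be coprime. There is a finite set $\mathcal B\subset\BZ^r\setminus\{0\}$ such that if $v\in\BZ^r$ is orthogonal to no element of $\mathcal B$, then every common zero of $F(x^v)$ and $G(x^v)$ in $\BC\setminus\{0\}$ is a root of unity.
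\end{thm}

\begin{thm}[Lawton]\label{thm:lawton}
If $F$ is a non-zero Laurent polynomial in $r$ variables and the sequence $v^{(n)}\in\BZ^r$ is generic, then $M(F(x^{v^{(n)}}))\to M(F)$.
\end{thm}

\begin{lemma}\label{lem:lift}
Let $P_n,A_n\in\BZ[x^{\pm1}]$ have bounded length. Then there are $r\ge0$, polynomials $F,G\in\BZ[y_1^{\pm1},\dots,y_r^{\pm1}]$ and, along a subsequence, a generic sequence $v^{(n)}\in\BZ^r$ such that $P_n=F(x^{v^{(n)}})$ and $A_n=G(x^{v^{(n)}})$.
\end{lemma}

\begin{proof}
Along a subsequence the lists of non-zero coefficients are constant. Using one variable for each monomial, we obtain a representation as required, except that it need not be generic. Among all such representations, along all subsequences, take one with $r$ minimal. If a non-zero $b\in\BZ^r$ were orthogonal to infinitely many $v^{(n)}$, we could write these vectors in a basis of the lattice $b^\perp\cap\BZ^r$. A monomial substitution in $F$ and $G$ would then reduce $r$ by one.
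\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Suppose the claim fails for some $C$. Then there are strongly non-reciprocal $f_n$ with $f_n(0)\ne0$ and $M(f_n)\le C$, such that $f_n\Phi$ has length greater than $n$ for every product $\Phi$ of cyclotomic polynomials. By Proposition~\ref{prop:ratio} and Lemma~\ref{lem:lift}, along a subsequence we have
\[
F(x^{v^{(n)}})f_n^*=G(x^{v^{(n)}})f_n\ne0
\]
with $F,G$ fixed and $v^{(n)}$ generic. Dividing $F$ and $G$ by their greatest common divisor preserves this identity, so we may assume that they are coprime.

Since $f_n$ and $f_n^*$ are coprime, there is a non-zero $R_n\in\BQ[x^{\pm1}]$ with
\[
F(x^{v^{(n)}})=f_nR_n,\qquad G(x^{v^{(n)}})=f_n^*R_n.
\]
For large $n$, Theorem~\ref{thm:BZ} shows that $R_n=c_nx^{t_n}\Phi_n$, where $c_n\in\BQ$ and $\Phi_n$ is a product of cyclotomic polynomials. The leading coefficient of $f_n$ is at most $C$ in modulus, and that of $f_nR_n$ is a non-zero integer, so $|c_n|\ge1/C$. Hence the length of $f_n\Phi_n$ is at most $C$ times the length of $F$, which is a contradiction.
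\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boyd}]
Let $\mathcal M$ be the set in question, and let $\mathcal M_1\subset\mathcal M$ consist of the measures of strongly non-reciprocal $f\in\BZ[x]$. We show that $\mathcal M=\overline{\mathcal M_1}$. Since $\mathcal M$ is countable, this proves both claims.

Let $F$ be strongly non-reciprocal and let $v^{(n)}$ be any generic sequence. Remove from $F(x^{v^{(n)}})$ the power of $x$ and all cyclotomic factors, and call the result $f_n$. By Theorem~\ref{thm:BZ}, applied to $F(y)$ and $F(y^{-1})$, the polynomial $f_n$ is strongly non-reciprocal for large $n$. By Theorem~\ref{thm:lawton}, $M(f_n)\to M(F)$. Thus $\mathcal M\subset\overline{\mathcal M_1}$.

Conversely, let $f_n\in\BZ[x]$ be strongly non-reciprocal, with $M(f_n)\to m<\infty$. By Theorem~\ref{thm:short} and Lemma~\ref{lem:lift}, along a subsequence $f_n\Phi_n=F(x^{v^{(n)}})$, with $\Phi_n$ a product of cyclotomic polynomials and $v^{(n)}$ generic. Theorem~\ref{thm:lawton} gives $m=M(F)$.

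Let $D$ be a greatest common divisor of $F(y)$ and $F(y^{-1})$ over $\BQ$, normalised to have coprime integer coefficients. Then $D(y^{-1})$ is also such a divisor, so $F/D$ is strongly non-reciprocal. For large $n$ the polynomial $D(x^{v^{(n)}})$ has coprime coefficients. It divides both $(f_n\Phi_n)(x)$ and $(f_n\Phi_n)(1/x)$, so all its non-zero roots are roots of unity. Its Mahler measure is therefore $1$, and $M(D)=1$ by Theorem~\ref{thm:lawton}. Hence $m=M(F/D)\in\mathcal M$.
\end{proof}

\section{Garsia's entropy and Mahler measure}
\label{sec:entropy}

Put $\la=1/\be$ and $h(\be)=H_\be\log\be$, and write $I$ for mutual information. Since $H(X_{[n]}\mid a_0)=H_{n-1}(\be)$, we have $H_n(\be)-H_{n-1}(\be)=I(a_0;X_{[n]})$. Adding an independent summand cannot increase the information about $a_0$, so
\begin{equation}\label{eq:increment}
I(a_0;X_{[n]})=\log2-H(a_0\mid X_{[n]})\quad\text{decreases to }h(\be).
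\end{equation}
If $h(\be)<\log2$, then $\be$ is a root of a polynomial with coefficients in $\{-1,0,1\}$, and hence is an algebraic unit. We will also use the elementary inequality
\begin{equation}\label{eq:binary}
-q\log q-(1-q)\log(1-q)\le2\sqrt q,\qquad 0\le q\le1.
\end{equation}

Varj\'u \cite{V-tr} proved that $h(\be)\to\log2$ as $M(\be)\to\infty$. The point of the next estimate is the factor $2-\be$, which makes it useful on the whole of $(1,2)$.

\begin{prop}\label{prop:mahler}
If $\be\in(1,2)$ is algebraic and $M=M(\be)\ge3$, then
\[
\log2-h(\be)\le8(2-\be)\exp\bigl(-(M-3)^2/16\bigr).
\]
\end{prop}

\begin{proof}
We may assume that $\be$ is a unit. Let $z_1,\dots,z_s$ be the conjugates of $\la$ in the open unit disc, so that $\prod|z_i|=1/M$. Put
\[
B(z)=\pm\prod_{i=1}^s\frac{z-z_i}{1-\overline{z_i}z}=\sum_{j\ge0}B_jz^j,
\]
with the sign chosen so that $B(0)=1/M$. The $B_j$ are real, and $\sum B_j^2=1$. If $u=\sum u_jz^j\in\BZ[z]$ vanishes at $\la$, then $u/B$ is holomorphic on the closed disc. As $\overline B=1/B$ on the circle, taking the mean of $u\overline B$ gives
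\begin{equation}\label{eq:pairing}
\sum_ju_jB_j=Mu_0.
\end{equation}

Suppose two words $a,a'\in\{0,1\}^{[n]}$ give the same value of $X_{[n]}$, with $a_0=1$ and $a_0'=0$. Put $d_j=a_j-a_j'$ for $j<n$ and $d_j=0$ for $j\ge n$. Then
\[
\sum_{j\ge1}(1+d_j)\la^j=\frac{2-\be}{\be-1}=:\eta.
\]
Let $k\ge0$ be the number of $j\ge1$ with $2^{-j}>\eta$. Since $\la>\frac12$, we must have $d_1=\dots=d_k=-1$. That is, $a$ begins with $10^k$ and $a'$ begins with $01^k$. Note also that
\[
2^{-k}\le\min\{1,2\eta\}\le4(2-\be).
\]

Put $c_j=B_j-B_{j+1}$, so that $\sum c_j^2\le4$. Applying \eqref{eq:pairing} to $u=(1-z)\sum d_jz^j$, we obtain $\sum d_jc_j=M$. The initial part of this sum telescopes:
\[
\sum_{j\le k}d_jc_j=B_0-2B_1+B_{k+1}\le\sqrt6<3.
\]
Therefore $T(a)=\sum_{k<j<n}c_j(2a_j-1)$ satisfies $T(a)-T(a')\ge2(M-3)$.

Call a word {\em bad} if it begins with $10^k$ and has $T\ge M-3$, or begins with $01^k$ and has $T\le-(M-3)$. We have shown that at least one of $a,a'$ is bad. By Hoeffding's inequality,
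\[
\BP(\text{bad})\le2^{-k}\exp\bigl(-(M-3)^2/8\bigr).
\]

Now let $x$ be a value of $X_{[n]}$ which does not determine $a_0$. Every word with value $x$ begins with $10^k$ or $01^k$, so such values have total probability at most $2^{-k}$. Moreover, for one of the two possible first digits, all words with value $x$ and that first digit are bad. By \eqref{eq:binary},
\[
H(a_0\mid X_{[n]}=x)\le2\,\BP(\text{bad}\mid X_{[n]}=x)^{1/2}.
\]
Averaging over $x$ and using the Cauchy--Schwarz inequality, we get
\[
H(a_0\mid X_{[n]})\le2\bigl(2^{-k}\,\BP(\text{bad})\bigr)^{1/2}\le8(2-\be)\exp\bigl(-(M-3)^2/16\bigr).
\]
The claim follows from \eqref{eq:increment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $H_\be\le1$, then $h(\be)<\log2$, so $\be$ is algebraic. Furthermore,
\[
\log2-h(\be)\ge\log2-\log\be\ge\tfrac12(2-\be).
\]
Since $8e^{-49/16}<\frac12$, Proposition~\ref{prop:mahler} gives $M(\be)<10$. Part (2) now follows from Theorem~\ref{thm:short}, with $L=L(10)$.
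\end{proof}

We turn to semicontinuity. The next lemma says that if non-reciprocal numbers of bounded Mahler measure converge, then their conjugates must follow.

\begin{lemma}\label{lem:conj}
Let $\be_n\to\be$ be as in Theorem~\ref{thm:lsc}, and assume that $M(\be_n)$ is bounded. Then $\be$ is algebraic. Let $f_n$ and $f$ be the minimal polynomials over $\BZ$ of $1/\be_n$ and $1/\be$. Along a subsequence, $f(0)$ divides $f_n(0)$, and every root of $f$ in the open unit disc is a limit of roots of $f_n$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:short}, there are polynomials $Q_n=f_n\Phi_n$ of bounded length, with $\Phi_n$ a product of cyclotomic polynomials. Along a subsequence each coefficient of $Q_n$ is eventually constant. The limit $Q$ has finite length, so $Q\in\BZ[x]$. Also $Q(0)=\pm f_n(0)\ne0$ for large $n$.

The convergence $Q_n\to Q$ is locally uniform in the open unit disc, so $Q(1/\be)=0$. Thus $\be$ is algebraic and $f$ divides $Q$ in $\BZ[x]$. In particular, $f(0)$ divides $f_n(0)$. By Hurwitz's theorem, every root of $f$ in the open disc is a limit of roots of $Q_n$. These are roots of $f_n$, because $\Phi_n$ vanishes only on the circle.
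\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsc}]
For each inequality we first pass to a subsequence along which the lower limit is a limit.

Consider the Mahler measure. We may assume that the limit is finite. By Jensen's formula, $M(f)=|f(0)|\prod|z|^{-1}$, the product being over the roots of $f$ in the open unit disc, and the same holds for $f_n$. So the inequality follows from Lemma~\ref{lem:conj}.

Now consider the entropy. We must show that $\lim h(\be_n)\ge h(\be)$, and we may assume that this limit is less than $\log2$. Then for large $n$ the $\be_n$ are units, and $M(\be_n)$ is bounded by Proposition~\ref{prop:mahler}. Lemma~\ref{lem:conj} gives $f(0)=\pm1$, so $\be$ is an algebraic integer. Let $z=(z_1,\dots,z_s)$ list the roots of $f$ in the open unit disc. Along a subsequence there are tuples $z^{(n)}\to z$ of roots of $f_n$. For a tuple $\zeta$ of $s$ points in the open disc put
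\[
V(\zeta)=\Bigl(\sum_{j\ge0}a_j\zeta_i^{\,j}\Bigr)_{1\le i\le s}\in\BC^s.
\]
The quantity $I(a_0;V(\zeta))$ is a projection entropy in the sense of \cite{FH}. We claim that
\begin{equation}\label{eq:sandwich}
h(\be_n)\ge I\bigl(a_0;V(z^{(n)})\bigr)\qquad\text{and}\qquad I\bigl(a_0;V(z)\bigr)\ge h(\be).
\end{equation}
This will finish the proof, because $V(z^{(n)})\to V(z)$ pointwise and mutual information is lower semicontinuous under convergence in distribution.

By Galois conjugation, the sum $X_{[m]}$ formed with the parameter $\be_n$ determines the $m$th partial sum of $V(z^{(n)})$. Letting $m\to\infty$ and using \eqref{eq:increment} and lower semicontinuity, we obtain the first inequality in \eqref{eq:sandwich}.

For the second one, form $X_{[m]}$ with the parameter $\be$. Given $a_0,\dots,a_{j-1}$, knowing $V(z)$ is the same as knowing the corresponding vector built from $a_j,a_{j+1},\dots$. So the chain rule gives
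\[
m\,I\bigl(a_0;V(z)\bigr)=I\bigl(a_0,\dots,a_{m-1};V(z)\bigr)\ge H_m(\be)-H\bigl(X_{[m]}\mid V(z)\bigr).
\]
The number $\be^mX_{[m]}$ is an algebraic integer in $\BQ(\be)$. Under an embedding which sends $\be$ into the closed unit disc, its image has modulus at most $m$. Under the embedding which sends $\be$ to $1/z_i$, its image is within $O(1)$ of $z_i^{-m}V(z)_i$. The algebraic integers form a lattice under the Minkowski embedding, so $V(z)$ leaves only $O(m^{\deg\be})$ possibilities for $X_{[m]}$. Hence $H(X_{[m]}\mid V(z))=O(\log m)$. It remains to divide by $m$ and let $m\to\infty$.
\end{proof}

\begin{rmk}\label{rmk:reciprocal}
Without the non-reciprocity assumption, Theorem~\ref{thm:short} or Theorem~\ref{thm:boyd} would imply Lehmer's conjecture. Similarly, either half of Theorem~\ref{thm:lsc} would imply that Salem numbers do not accumulate at $1$. Indeed, if they did, then their powers, which are again Salem numbers, would be dense in $(1,2)$. But a Salem number has $M(\be)=\be$ and, by \eqref{eq:BV}, $H_\be\le1$, whereas a transcendental number has $M(\be)=\infty$ and $H_\be>1$.
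\end{rmk}

\section{Sparse overlaps}
\label{sec:sparse}

In this section we prove Theorem~\ref{thm:sparse}. The overall scheme comes from the proofs of the exact overlaps conjecture by OpenAI \cite{OAI-dim} and by Kittle and Kogler \cite{KK}. There, disjoint blocks of digits are placed so that they all contribute at one scale, and sums of independent copies are used to control thinly spread entropy. The use of the central limit theorem goes back to \cite{Hochman}, and we take average entropy and the decomposition into two-point measures from \cite{V-ac}. What we add is the replacement of intervals of digits by the sets of Lemma~\ref{lem:folner}, together with the count \eqref{eq:count} below. This makes all the constants independent of $\be$.

Let $Y$ be a bounded real random variable. Its average entropy at scale $r>0$ is
\[
H(Y;r)=\int_0^1H(\lfloor Y/r+u\rfloor)\,du.
\]
Let $U$ be uniform on $[0,1]$ and $b$ uniform on $\{0,1\}$, with $Y,U,b$ independent. Then $H(Y;r)+\log r$ is the differential entropy of $Y+rU$ (see \cite{V-ac}). Since $U+b$ is uniform on $[0,2]$,
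\[
e(Y,r):=\frac{H(Y;r)-H(Y;2r)}{\log2}=\frac{H(b\mid Y+rU+rb)}{\log2}\in[0,1].
\]
The last expression shows that $e(Y,r)$ does not decrease when an independent variable is added to $Y$.

Let $1-\theta(Y,r)$ be the total variation distance between the laws of $Y+rU$ and $Y+rU+r$. If $F$ is the distribution function of $Y$, then
\begin{equation}\label{eq:tv}
1-\theta(Y,r)=\frac1{2r}\int|F(x)-2F(x-r)+F(x-2r)|\,dx.
\end{equation}
Let $q$ be the smaller of the two conditional probabilities of $b$ given $Y+rU+rb$. Then $\BE q=\theta(Y,r)/2$. The binary entropy of $q$ lies between $2q\log2$ and $2\sqrt q$, so
\begin{equation}\label{eq:theta}
\theta(Y,r)\le e(Y,r)\le3\sqrt{\theta(Y,r)}.
\end{equation}

Finally, for $k\in\BZ$ put
\[
g(Y,k)=\frac1{\log\be}\int_{\la^{k+1}}^{\la^k}e(Y,r)\,\frac{dr}r\in[0,1].
\]
By scaling, $g(X_{S+t},k+t)=g(X_S,k)$ for all $t\in\BZ$. If $Y$ takes finitely many values, then $H(Y;r)$ tends to $H(Y)$ as $r\to0$ and to $0$ as $r\to\infty$. Hence the integral of $e(Y,r)\,dr/r$ telescopes, and
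\begin{equation}\label{eq:total}
\sum_{k\in\BZ}g(Y,k)=\frac{H(Y)}{\log\be}.
\end{equation}

\begin{lemma}\label{lem:upper}
For every finite $S\subset\BZ$ and every $k\in\BZ$ we have $g(X_S,k)\le\dim(\mu_\be)$.
\end{lemma}

\begin{proof}
Let $X=\sum_{j\ge1}a_j\la^j$. For all large $t$ the variable $X$ is the sum of $X_{S+t}$ and an independent variable, so $g(X_S,k)\le g(X,k+t)$. By exact dimensionality, $H(X;r)/\log(1/r)\to\dim(\mu_\be)$ as $r\to0$. Telescoping as above, we find that $\frac1n\sum_{j=1}^ng(X,j)\to\dim(\mu_\be)$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:saturate}
For every $\de\in(0,1)$ there are a constant $c(\de)$, independent of $\be$, and an integer $k_0=k_0(\de,\be)$ with the following property. Let $0<p\le1$ and $m\ge c(\de)p^{-6}$. If $Y_1,\dots,Y_m$ are independent, take finitely many values and satisfy $g(Y_i,k)\ge p$, then
\[
g(Y_1+\dots+Y_m,\,k-k_0)\ge1-\de.
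\]
\end{lemma}

\begin{proof}
By scaling, assume $k=0$. Put $\tau=p^2/9$ and fix $i$. By \eqref{eq:theta}, there is $r\in[\frac12,1]$ with $\theta(Y_i,r)\ge\tau$. So we can couple two copies $(Y,U)$ and $(Y',U')$ of the pair $(Y_i,U)$ in such a way that
\[
Y+rU=Y'+rU'+r
\]
with probability at least $\tau$. On this event $r(1-U)\le Y-Y'\le2$. Since $\BP(1-U<\tau/2)=\tau/2$, the event $\mathcal A=\{\tau/4\le Y-Y'\le2\}$ has probability at least $\tau/2$.

Take fair bits $b_i,b_i'$, independent of each other and of $(Y,Y')$. On $\mathcal A$ put $V_i=Y'$ and $D_i=Y-Y'$. Off $\mathcal A$ put $V_i=Y'+b_i'(Y-Y')$ and $D_i=0$. Then $V_i+b_iD_i$ is a fair choice between $Y$ and $Y'$, so it has the law of $Y_i$. We carry out this construction independently for each $i$.

By Chebyshev's inequality, outside an event of probability at most $8/(m\tau)$, at least $m\tau/4$ of the $D_i$ are non-zero. In that case
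\[
\sigma^2:=\tfrac14\sum D_i^2\ge m\tau^3/256.
\]
Condition on values of all the $V_i$ and $D_i$ for which this holds. Let $F$ be the conditional distribution function of $\sum(V_i+b_iD_i)$, and let $G$ be the normal distribution function with the same mean and with variance $\sigma^2$. The $L^1$ form of the Berry--Esseen theorem \cite{Goldstein} bounds $\int|F-G|$ by $\sigma^{-2}$ times the sum of the third absolute central moments of the summands. Thus
\[
\int|F-G|\le\sigma^{-2}\sum(D_i/2)^3\le1.
\]
Also $\int|G''|\le1/\sigma$. So the right-hand side of \eqref{eq:tv}, at a scale $\rho$, is at most $2/\rho+\rho/\sigma$. It is convex in $F$, so we may average over the conditioning. By \eqref{eq:theta},
\[
1-e(Y_1+\dots+Y_m,\rho)\le\frac8{m\tau}+\frac2\rho+\frac{16\rho}{\sqrt{m\tau^3}}.
\]
If $c(\de)$ is large enough, this is at most $\de$ for all $\rho\in[4/\de,16/\de]$. As $\be<2$, this interval contains $[\be^{k_0-1},\be^{k_0}]$ for some integer $k_0$, and the claim follows.
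\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Put $\alpha=\dim(\mu_\be)$. If $j=\min S$ and $n$ is so large that $S\subset j+[n]$, then by \eqref{eq:increment},
\[
H(X_S)-H(X_{S\setminus\{j\}})=I(a_j;X_S)\ge I(a_j;X_{j+[n]})\ge h(\be).
\]
By induction, $H(X_S)\ge|S|h(\be)$. Thus $H_\be^{(K)}\ge H_\be\ge\alpha$, which gives the first inequality.

For the second inequality we may assume that $\e<1$ and $\alpha\le1-\e$. Choose $n$ with $2<\be^n\le2\be$. By \cite[Proposition~2.1]{HS}, $H_\be\ge H_{\be^n}\ge\log2/\log(2\be)$. In view of Theorem~\ref{thm:HV}, it follows that
\[
\log\be\ge\e\log2.
\]

\smallskip\noindent{\em Scales with little entropy are negligible.}
For a finite set $S$ and $0<p\le1$, let $N_S(p)$ be the number of $k$ with $g(X_S,k)\ge p$. Let $Y$ be the sum of $m'=\lceil c(\frac12)p^{-6}\rceil$ independent copies of $X_S$. By Lemma~\ref{lem:saturate}, $g(Y,k)\ge\frac12$ for at least $N_S(p)$ values of $k$. On the other hand, $Y$ takes at most $(m'+1)^{|S|}$ values. So \eqref{eq:total} yields
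\begin{equation}\label{eq:count}
N_S(p)\le\frac{2|S|\log(m'+1)}{\log\be}\le c_1\e^{-1}|S|\log(2/p),
\end{equation}
where $c_1$ is an absolute constant. We can therefore fix $p\in(0,1]$, depending only on $\e$, such that for every $S$,
\begin{equation}\label{eq:thin}
\sum_{k:\ g(X_S,k)<p}g(X_S,k)\le\int_0^pN_S(t)\,dt\le\frac\e3|S|.
\end{equation}

\smallskip\noindent{\em Construction of disjoint blocks.}
Put $m=\lceil c(\e/2)p^{-6}\rceil$. Define $n_0=0$ and $n_{i+1}=n_i+\kappa(n_i,\e/3)$, and let $K=n_m$. This number depends only on $\e$. Suppose, for a contradiction, that $H_\be^{(K)}>\alpha+\e$. We construct disjoint sets $S_1,\dots,S_m\subset\BZ$ with
\[
|S_i|\le n_i-n_{i-1},\qquad g(X_{S_i},0)\ge p.
\]

Assume that $S_1,\dots,S_i$ have been found, where $0\le i<m$, and let $J$ be their union. By Lemma~\ref{lem:folner}, applied to $-J$, there is a non-empty $S$ with $|S|\le n_{i+1}-n_i\le K$ and $|S-J|\le(1+\e/3)|S|$. By \eqref{eq:total} and our assumption,
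\[
\sum_{k\in\BZ}g(X_S,k)>(\alpha+\e)|S|.
\]
By Lemma~\ref{lem:upper}, the terms with $k\in S-J$ contribute at most $(\alpha+\e/3)|S|$. By \eqref{eq:thin}, the terms smaller than $p$ contribute at most $\e|S|/3$. Hence $g(X_S,k)\ge p$ for some $k\notin S-J$. The set $S_{i+1}=S-k$ is disjoint from $J$ and satisfies $g(X_{S_{i+1}},0)\ge p$, as required.

The variables $X_{S_1},\dots,X_{S_m}$ are independent. So Lemma~\ref{lem:saturate}, with $\de=\e/2$, gives
\[
g(X_{S_1\cup\dots\cup S_m},-k_0)\ge1-\e/2>\alpha.
\]
This contradicts Lemma~\ref{lem:upper}, and the second inequality is proved.

Finally, if $\alpha<1-\e$, then $H_\be^{(K)}<1$. So $H(X_S)<|S|\log2$ for some $S$ with $|S|\le K$. Two different choices of the digits on $S$ then give the same sum, and their difference provides the required polynomial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amara} M. Amara, {\em Ensembles ferm\'es de nombres alg\'ebriques}, Ann. Sci. \'Ecole Norm. Sup. (3) {\bf 83} (1966), 215--270.

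\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, {\em Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. IMRN (2007), no.~19, Art. ID rnm057.

\bibitem{Boyd} D. W. Boyd, {\em Speculations concerning the range of Mahler's measure}, Canad. Math. Bull. {\bf 24} (1981), 453--469.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, {\em Entropy of Bernoulli convolutions and uniform exponential growth of linear groups}, J. Anal. Math. {\bf 140} (2020), 443--481.

\bibitem{CFMZ} G. Cheng, X. Fang, X. Ma and H. Zhang, {\em Strict Hausdorff-dimension drop for quartic Salem Bernoulli convolutions}, preprint (2026), arXiv:2610.12072.

\bibitem{DS} E. Dobrowolski and C. Smyth, {\em Mahler measures of polynomials that are sums of a bounded number of monomials}, Int. J. Number Theory {\bf 13} (2017), 1603--1610.

\bibitem{FF} D.-J. Feng and Z. Feng, {\em Estimates on the dimension of self-similar measures with overlaps}, J. Lond. Math. Soc. (2) {\bf 105} (2022), 2104--2135.

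\bibitem{FH} D.-J. Feng and H. Hu, {\em Dimension theory of iterated function systems}, Comm. Pure Appl. Math. {\bf 62} (2009), 1435--1500.

\bibitem{Garsia63} A. M. Garsia, {\em Entropy and singularity of infinite convolutions}, Pacific J. Math. {\bf 13} (1963), 1159--1169.

\bibitem{Goldstein} L. Goldstein, {\em Bounds on the constant in the mean central limit theorem}, Ann. Probab. {\bf 38} (2010), 1672--1689.

\bibitem{HS} K. G. Hare and N. Sidorov, {\em A lower bound for the dimension of Bernoulli convolutions}, Exp. Math. {\bf 27} (2018), 414--418.

\bibitem{Hochman} M. Hochman, {\em On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) {\bf 180} (2014), 773--822.

\bibitem{KK} S. Kittle and C. Kogler, {\em The exact overlaps conjecture for self-similar measures on the real line}, preprint (2026), arXiv:2610.10511.

\bibitem{KPV} V. Kleptsyn, M. Pollicott and P. Vytnova, {\em Uniform lower bounds on the dimension of Bernoulli convolutions}, Adv. Math. {\bf 395} (2022), Paper No. 108090.

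\bibitem{Lawton} W. M. Lawton, {\em A problem of Boyd concerning geometric means of polynomials}, J. Number Theory {\bf 16} (1983), 356--362.

\bibitem{OAI-sing} OpenAI, {\em Arithmetic classification and non-Pisot singularity for Bernoulli convolutions}, preprint (2026), github.com/openai/math.

\bibitem{OAI-dim} OpenAI, {\em The entropy-rate dimension formula for self-similar measures on the line}, preprint (2026), github.com/openai/math.

\bibitem{Salem} R. Salem, {\em A remarkable class of algebraic integers. Proof of a conjecture of Vijayaraghavan}, Duke Math. J. {\bf 11} (1944), 103--108.

\bibitem{Schinzel} A. Schinzel, {\em Polynomials with special regard to reducibility}, with an appendix by U. Zannier, Cambridge University Press, 2000.

\bibitem{Smyth} C. J. Smyth, {\em On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. {\bf 3} (1971), 169--175.

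\bibitem{V-ac} P. P. Varj\'u, {\em Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. {\bf 32} (2019), 351--397.

\bibitem{V-tr} P. P. Varj\'u, {\em On the dimension of Bernoulli convolutions for all transcendental parameters}, Ann. of Math. (2) {\bf 189} (2019), 1001--1011.

\bibitem{V-survey} P. P. Varj\'u, {\em Entropy rates in the dimension theory of self-similar measures}, preprint (2025), arXiv:2509.22042.

\end{thebibliography}

\end{document}
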